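\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\def\F{\mathbb{F}}
\def\G{\mathbb{G}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\cC{\mathcal{C}}
\def\cG{\mathcal{G}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cW{\mathcal{W}}
\def\cY{\mathcal{Y}}
\def\fp{\mathfrak{p}}
\def\bw{\mathbf{w}}
\def\bg{\mathbf{g}}
\def\bU{\mathbf{U}}
\def\bz{\boldsymbol{\zeta}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[The Ailon--Rudnick problem in characteristic $p$]{On the Ailon--Rudnick problem in positive characteristic: a converse to Silverman's theorem}
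\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Silverman showed that for polynomials $a,b\in\F_q[T]$ the degree of $\gcd(a^n-1,b^n-1)$ can be of order $n$, so that the theorems of Bugeaud--Corvaja--Zannier and Ailon--Rudnick fail in characteristic $p$. We prove, with a power saving, that the Frobenius map is the only cause of this failure. For a pair without extra symmetries and every $n$ prime to $p$,
$$
\deg\gcd(a^n-1,b^n-1)=\max_{j\ge1}\frac{\gcd(n,q^j-1)^2}{q^j}+O(n^{3/4}).
$$
We also prove an upper bound of this shape for the $n$-torsion points on any curve in $\G_m^2$ other than a coset, and an inverse theorem for $\gcd(u-1,v-1)$, where $u,v$ are $S$-units of a function field. All constants are independent of $p$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

For multiplicatively independent integers $a,b\ge2$, Bugeaud, Corvaja and Zannier~\cite{BCZ} proved that $\log\gcd(a^n-1,b^n-1)=o(n)$, and this was extended to $S$-units in~\cite{CZ05}. For $a,b\in\C[T]$, Ailon and Rudnick~\cite{AR} showed that the degree of this greatest common divisor is bounded. Ostafe~\cite{Os} obtained a bound depending only on $\deg a$ and $\deg b$, and treated $\gcd(h_1(a^n),h_2(b^m))$ and products of powers.

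The remaining classical case, that of $\F_q[T]$, behaves differently, even for exponents prime to the characteristic $p$. If $Q$ is a power of $q$ and $n=Q-1$, then every $t\in\F_Q$ with $a(t)b(t)\ne0$ is a common root of $a^n-1$ and $b^n-1$. Using exponents $n=(Q-1)/r$, Silverman~\cite{Si} proved that
$$
\deg\gcd(a^n-1,b^n-1)\ge cn
$$
for infinitely many $n$ in any residue class modulo a power of $q$. This raises two questions. Is there any other way for the degree to be large? And what are the true constants, a point left open in~\cite[Remark~2]{Si}?

The main upper bound so far is due to Corvaja and Zannier~\cite[Theorem~2]{CZ13}. For $S$-units $u,v$ of degree at most $d$, multiplicatively independent modulo constants and with non-zero differentials, on a curve with Euler characteristic $-\chi$, it gives
\begin{equation}\label{eq:CZ}
\deg\gcd(u-1,v-1)\ll(\chi d^2)^{1/3}+d^2/p.
\end{equation}
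This is trivial for $d\ge p$, so it gives no information when the field is fixed and $n\to\infty$. Similar restrictions in terms of $p$ occur in the earlier bounds of Garcia and Voloch~\cite{GV} and Heath-Brown and Konyagin~\cite{HBK}, and in the recent incidence theorems of Lewko~\cite{Le} and Miao and Xie~\cite{MX}. In arbitrary finite fields, sum-product methods save a small power of $n$ when $a$ and $b$ are linear, under conditions on subfields; see Zhelezov~\cite{Zh}, Mohammadi~\cite{Mo} and the discussion in~\cite[Section~1]{Sc}. For related results on sumsets of subgroups see~\cite{CCS}, and for transcendental coefficients see~\cite{GHT}. For a general pair $a,b\in\F_q[T]$ we know of no earlier upper bound better than $O(n)$.

In this paper we answer both questions. Our starting point is the Wronskian method of~\cite{CZ08,CZ13}, a relative of Stepanov's method, together with the $p$-adic behaviour of orders of contact found by St\"ohr and Voloch~\cite{SV}. The new part is an analysis of what happens when the Wronskian method fails. We show that the failure is caused by one family of plane curves of small degree. This family is defined over the field of $Q$-th powers, and after a translation it has small height. These two facts force it to consist of translates of a single curve, which is Silverman's construction. The shape of the answer resembles the Mordell--Lang theorem of Moosa and Scanlon~\cite{MS}, which we do not use.

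\subsection{Conventions and notation}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$, the letter $Q$ stands for a power of $p$, and $n$ is a positive integer prime to $p$. The last condition loses nothing, since $a^{pn}-1=(a^n-1)^p$. Implied constants never depend on $k$, $p$ or $n$.

We write $\G=(k^*)^2$, and $\mu_n^2$ for its $n$-torsion subgroup. For $\bw\in\G$, $m\in\Z^2$ and $r\in\Z$ we put $\bw^m=w_1^{m_1}w_2^{m_2}$ and $[r]\bw=(w_1^r,w_2^r)$. An \emph{isogeny} is a map $\bw\mapsto(\bw^{e_1},\bw^{e_2})$ with linearly independent $e_1,e_2\in\Z^2$, and its degree is $|\det(e_1,e_2)|$. Curves in $\G$ are closed and irreducible, and the degree of a curve is the total degree of its equation. A \emph{coset} is a translate of a one-dimensional subtorus.

Let $X$ be a smooth projective curve over $k$ of genus $g_X$, with function field $K$. Let $S\subset X$ be a finite set, and put
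$$
\chi=2g_X-2+\#S.
$$
An \emph{$S$-unit} is an element of $K^*$ without zeros or poles outside $S$. A pair of functions is \emph{independent} if it is multiplicatively independent modulo $k^*$, and \emph{separable} if its members are not both $p$-th powers. If there is an independent pair of $S$-units, then $\#S\ge3$ and so $\chi\ge1$.

The following notion describes the exceptions in our results.

\begin{definition}
A \emph{Frobenius symmetry} of a curve $\cC\subset\G$ is a map $F(\bw)=\bg\cdot[\varepsilon Q]\bw$, with $\bg\in\G$, $\varepsilon=\pm1$ and $Q>1$, such that $F(\cC)=\cC$. We call $\varepsilon Q$ its \emph{exponent}.
\end{definition}

\subsection{Our results: \texorpdfstring{$S$}{S}-units}

For an independent separable pair $\varphi=(u,v)$ of $S$-units, we put
$$
d=\max(\deg u,\deg v),\qquad N=\#\{x\in X\setminus S:\ u(x)=v(x)=1\}.
$$
Clearly $N\le d$. Counting with multiplicities changes $N$ by at most $\chi$, as one sees from the zeros of $du/u$ or $dv/v$. Our first result is proved in Section~\ref{sec:pfA}.

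\begin{theorem}\label{thm:units}
Suppose that $N\ge19(\chi d^2)^{2/5}$. Then there are a power $Q$ of $p$, an isogeny $\psi$, a curve $\cY\subset\G$ and non-constant pairs of $S$-units $y=(y_1,y_2)$ and $z=(z_1,z_2)$ with the following properties. Both $y$ and $z$ map $X\setminus S$ into $\cY$, the functions $z_1,z_2$ are $Q$-th powers, and
$$
\psi\circ\varphi=y/z.
$$
Moreover,
$$
\deg\psi\le144\Bigl(\frac dN\Bigr)^2,\qquad \deg y_i\le576\chi\Bigl(\frac dN\Bigr)^2,\qquad \frac N{2\chi}\le Q\le\frac{36d^2}N.
$$
\end{theorem}

Silverman's pairs $\varphi=(a^n,b^n)$ with $n=(Q-1)/r$ are the case $\psi=[r]$, $y=(a^{-1},b^{-1})$, $z=[Q]y$. For them $N$ is of order $Q/r^2$ when $Q$ is large, so the upper bounds for $\deg\psi$ and $Q$ have the right order.

\subsection{Our results: powers}

For $n$-th powers we obtain a better exponent and a main term. For a power $q$ of $p$, put
$$
\Delta_q(n)=\max_{j\ge1}\frac{\gcd(n,q^j-1)^2}{q^j},\qquad
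\Delta^*_q(n)=\max_{j\ge1}\frac{\gcd(n,q^j+1)^2}{q^j}.
$$
Here $\gcd(n,Q-1)^2/Q$ is the expected number of points of $\mu_n^2$ among the $\F_Q$-points of a curve. The next theorem is proved in Section~\ref{sec:pfB}.

\begin{theorem}\label{thm:curves}
Let $\cC\subset\G$ be a curve of degree $D$ which is not a coset. Then either $\#(\cC\cap\mu_n^2)\ll n^{3/4}$, or there are $\varepsilon=\pm1$ and $Q\ll n^{5/4}$ such that all but $O(n^{1/2})$ points of $\cC\cap\mu_n^2$ are fixed by a Frobenius symmetry of $\cC$ of exponent $\varepsilon Q$. In all cases,
\begin{equation}\label{eq:curves}
\#(\cC\cap\mu_n^2)\ll n^{3/4}+\Delta_p(n)+\Delta_p^*(n).
\end{equation}
The implied constants depend only on $D$.
\end{theorem}

As the constants depend only on the degree, we obtain in Section~\ref{sec:pfC} a counterpart in characteristic $p$ of~\cite[Theorem~1.2]{Os}, for equal exponents.

\begin{theorem}\label{thm:upper}
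Let $a,b\in k[T]$ be independent, and let $h_1,h_2\in k[T]$ satisfy $h_1(0)h_2(0)\ne0$. Then
$$
\deg\gcd\bigl(h_1(a^n),h_2(b^n)\bigr)\ll\deg h_1\deg h_2\,\bigl(n^{3/4}+\Delta_p(n)\bigr),
$$
where the implied constant depends only on $\deg a$ and $\deg b$. Moreover, $\Delta_p(n)\le n^{3/4}$ for all but $O(Y^{1/4}(\log Y)^2)$ exponents $n\le Y$.
\end{theorem}

The linear case extends the bound of Garcia and Voloch to all finite fields, with $3/4$ in place of $2/3$.

\begin{corollary}\label{cor:shift}
Let $\cG\subseteq\F_q^*$ be a subgroup of order $n$, and let $\lambda_1,\lambda_2\in\F_q^*$. Then, with an absolute implied constant,
$$
\#\{(w_1,w_2)\in\cG^2:\ \lambda_1w_1+\lambda_2w_2=1\}\ll n^{3/4}+\max_{\F_Q\subseteq\F_q}\frac{\#(\cG\cap\F_Q)^2}{Q}.
$$
\end{corollary}

To get an asymptotic formula with leading coefficient $1$, we exclude extra symmetries. We call a pair of non-constant polynomials $a,b\in\F_q[T]$ \emph{rigid} if the following hold over $k=\overline{\F}_q$:
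\begin{itemize}
\item[(R1)] $k(a,b)=k(T)$;
\item[(R2)] for each prime $\ell\ne p$, the product $a^ib^j$ is an $\ell$-th power in $k(T)$ only if $\ell$ divides $i$ and $j$;
\item[(R3)] if $\sigma\in\mathrm{Gal}(\F_q/\F_p)$ and $L\in k[T]$ of degree one are such that $a^\sigma(L)/a$ and $b^\sigma(L)/b$ are constant, then $\sigma=1$ and both constants equal $1$.
\end{itemize}
For instance, the pair $T,T+1$ of~\cite[Example~1]{Si} is rigid for $q=p$. The last two results are proved in Section~\ref{sec:pfD}.

\begin{theorem}\label{thm:asymp}
Let $a,b\in\F_q[T]$ be a rigid pair. Then, for all $n$ prime to $p$,
$$
\deg\gcd(a^n-1,b^n-1)=\Delta_q(n)+O(n^{3/4}),
$$
where the implied constant depends only on $\deg a$ and $\deg b$.
\end{theorem}

\begin{corollary}\label{cor:limit}
For a rigid pair, the limit points of the sequence $n^{-1}\deg\gcd(a^n-1,b^n-1)$, $p\nmid n$, are exactly $0$ and the numbers $1/j$ with $j\ge1$ and $p\nmid j$.
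\end{corollary}

When $d$ is small compared with $p$, the bound~\eqref{eq:CZ} remains stronger than ours. We return to the exponent in Section~\ref{sec:final}.

\section{Preliminaries}

\subsection{Curves in the torus}

\begin{lemma}\label{lem:RH}
If $y$ is an independent separable pair of $S$-units, then $[K:k(y)]\le\chi$.
\end{lemma}

\begin{proof}
The extension $K/k(y)$ is separable. Let $X'$ be the curve with function field $k(y)$, and let $S'\subset X'$ be the set of zeros and poles of $y_1$ and $y_2$. Then $\#S'\ge3$, and the preimage of $S'$ lies in $S$. The Riemann--Hurwitz formula gives $\chi\ge[K:k(y)](2g_{X'}-2+\#S')\ge[K:k(y)]$.
\end{proof}

Let $\cC\subset\G$ be a curve of degree $D$ which is not a coset. We attach to it its smooth projective model $X$, the pair $\iota$ of coordinate functions, and the set $S$ of their zeros and poles. Then $\iota$ is independent and separable, it maps $X\setminus S$ onto $\cC$, and its members have degree at most $D$. Also $\chi\le(D-1)(D-2)-2+3D=D^2$. Note that $[Q]\cC$ is the curve obtained by raising the coefficients of the equation of $\cC$ to the power $Q$.

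\begin{lemma}\label{lem:transl}
Let $\cC$ be as above.
\begin{itemize}
\item[(i)] The stabiliser $H=\{\bg\in\G:\bg\cC=\cC\}$ has at most $D^2$ elements.
\item[(ii)] Let $\psi$ be an isogeny and let $r_1,r_2$ be integers with $0<|r_1|<|r_2|$. If $[r_2]\psi(\cC)$ is a translate of $[r_1]\psi(\cC)$, then $r_2/r_1$ is the exponent of a Frobenius symmetry of $\cC$.
\end{itemize}
\end{lemma}

\begin{proof}
As $\cC$ is not a coset, there are $\bw,\bw'\in\cC$ with $\bg=\bw'/\bw\notin H$. Then $H\bw\subseteq\cC\cap\bg^{-1}\cC$, and (i) follows from B\'ezout's theorem.

For (ii), note that the preimage of $[r]\cC$ under $[r]$ is the union of the curves $\bz\cC$ with $[r]\bz=(1,1)$. Hence, for any curve $\cC'$ and any $\bg'\in\G$,
\begin{equation}\label{eq:lift}
[r]\cC'=\bg'\cdot[r]\cC\quad\Longrightarrow\quad\cC'=\bg\cC\ \text{ for some $\bg$ with }[r]\bg=\bg'.
\end{equation}
Composing with another isogeny, we may assume that $\psi=[r]$ and that $\#H$ divides $r$. By~\eqref{eq:lift}, the curve $\cC_0=[r]\cC$ has trivial stabiliser. So if $p\nmid j$, then $[j]$ maps $\cC_0$ birationally onto its image, and the degree of the first coordinate function is multiplied by $|j|$. This degree is not zero, and it does not change when a curve is translated or replaced by its image under $[p]$. Therefore $r_1$ and $r_2$ have the same prime-to-$p$ part, up to sign. Thus $r_2=\varepsilon Qr_1$ with $Q>1$. By~\eqref{eq:lift} with $rr_1$ in place of $r$, the curve $[\varepsilon Q]\cC$ is a translate of $\cC$.
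\end{proof}

\begin{lemma}\label{lem:Weil}
Let $F$ be a Frobenius symmetry of $\cC$ of exponent $\varepsilon Q$, and put $h=\gcd(n,Q-\varepsilon)$. The number of points of $\cC\cap\mu_n^2$ fixed by $F$ is $O(h^2/Q+Q^{1/2})$. If $F=[Q]$ and $[r]^{-1}\cC$ is irreducible for all $r$ prime to $p$, this number is $h^2/Q+O(Q^{1/2})$. The implied constants depend only on $D$.
\end{lemma}

\begin{proof}
After translating $\cC$ by the inverse of one such point, we may assume that $F=[\varepsilon Q]$. This is the Frobenius endomorphism of an $\F_Q$-structure on $\G$ (split if $\varepsilon=1$, twisted by inversion otherwise), for which $\cC$ is defined over $\F_Q$. The rational points of $\G$ form the group $\mu_{Q-\varepsilon}^2$, so we are counting $\cC\cap\mu_h^2$. Put $r=(Q-\varepsilon)/h$. Then $r^2\,\#(\cC\cap\mu_h^2)$ is the number of $\F_Q$-points of $[r]^{-1}\cC$.

This is a reduced, possibly reducible, curve of degree $rD$. By Kummer theory, the number $\kappa$ of its geometric components is the number of $m\in(\Z/r\Z)^2$ for which $\iota^m$ is an $r$-th power. For such $m$ we have $\dv\iota^m\equiv0\pmod r$. The matrix of $m\mapsto\dv\iota^m$ has a non-zero $2\times2$ minor of absolute value at most $2D^2$, so $\kappa\le2D^2$.

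The genera, the singularities and the points at infinity contribute $O(r^2)$ in total. So the Hasse--Weil bound gives at most $\kappa Q+O(r^2Q^{1/2})$ rational points, and $Q+O(r^2Q^{1/2})$ if $\kappa=1$. Finally, $Q/r^2=h^2/Q+O(1)$.
\end{proof}

\subsection{Orders of contact}

In the rest of Section~2, $\varphi=(u,v)$ is an independent separable pair of $S$-units, and $d,N$ are as in Theorem~\ref{thm:units}. Let $\cP_t$ be the space of polynomials of degree at most $t$ in $K[U,V]$. We write $\bU^m=U^{m_1}V^{m_2}$.

For $P=\sum p_m\bU^m\in K[U,V]$, let $\nu(P)\in\{0,1,\ldots,\infty\}$ be the order of vanishing along the diagonal of $X\times X$ of the function
$$
P^\sharp(x,x')=\sum_m p_m(x)\varphi(x')^m.
$$
This is the order of contact of the curve $P=0$ with $\varphi(X)$ at the generic point. We have $\nu(PP')=\nu(P)+\nu(P')$, and $\nu(P)\ge1$ if and only if $P(u,v)=0$. Put $I_M=\{P:\nu(P)\ge M\}$.

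If $\tau\in K\setminus K^p$, then $\xi=\tau(x')-\tau(x)$ is a local equation of the diagonal at its generic point. The completed local ring there is $K[[\xi]]$, with $K$ embedded through the first variable. We may take $\tau=u$ or $\tau=v$, and therefore
$$
K[U,V]/I_M\simeq K[\xi]/(\xi^M).
$$
Let $D_j$ be the Hasse derivatives of $K$ with respect to a fixed $\tau$. They act on polynomials coefficientwise. Recall that $D_Q(f^Q)=(D_1f)^Q$, and that $D_1f=0$ if and only if $f\in K^p$.

\begin{lemma}\label{lem:contact}
\begin{itemize}
\item[(i)] We have $\nu(D_jP)\ge\nu(P)-j$. Equality holds if $\nu(P)$ is finite and $p\nmid\binom{\nu(P)}j$.
\item[(ii)] The ideal $\fp_Q=\{P\in K^Q[U,V]:P(u,v)=0\}$ is maximal, has codimension $Q$ over $K^Q$, and $I_Q=K\otimes_{K^Q}\fp_Q$.
\item[(iii)] Let $G,G'\in I_M$ be non-zero coprime polynomials of degrees $s,t$, where $M\ge1$. Then $M\le st$, and $\cP_{s+t-2}$ maps onto $K[U,V]/I_M$.
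\end{itemize}
\end{lemma}

\begin{proof}
(i) The function $(D_jP)^\sharp$ is the $j$-th Hasse derivative of $P^\sharp$ in the first variable. Write $P^\sharp=\xi^\nu E$ with $E$ a unit along the diagonal. By the Leibniz rule, this derivative is $(-1)^j\binom\nu j\xi^{\nu-j}E$ plus terms of higher order.

(ii) Since $\varphi$ is separable, $K^Q[u,v]=K$, which has degree $Q$ over $K^Q$. If $P$ has coefficients in $K^Q$, then $P^\sharp\equiv P(u,v)(x')\pmod{\xi^Q}$. So $K\otimes\fp_Q\subseteq I_Q$, and both have codimension $Q$.

(iii) The homogenised polynomials define a complete intersection $Z$ of length $st$ in the projective plane. The Koszul complex shows that $H^1(\mathcal I_Z(s+t-2))=0$. So forms of degree $s+t-2$ map onto $H^0(\cO_Z)$. The ring $K[U,V]/(G,G')$ is a direct factor of $H^0(\cO_Z)$, and it maps onto $K[U,V]/I_M$.
\end{proof}

We also use the following count. Over any field, if $G$ has degree $s$ and $t\ge s$, then the polynomials of degree at most $t$ modulo the multiples of $G$ form a space of dimension
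\begin{equation}\label{eq:dim}
st-s(s-3)/2.
\end{equation}

\subsection{A Wronskian estimate}

The next two lemmas are a form of the method of~\cite{CZ08,CZ13} which does not require any Wronskian to be non-zero.

For $P=\sum p_m\bU^m\in\cP_t$, put $P^*=P(uU,vV)$. We identify $P^*$ with its vector of coefficients $c=(p_m\varphi^m)_m\in K^R$, where $R=\dim\cP_t$. Then
$$
P^\sharp(x,x')=\sum_mc_m(x)\frac{\varphi(x')^m}{\varphi(x)^m}.
$$
Let $\cW_{t,M}$ be the subbundle of $\cO_X^R$ with generic fibre $\{P^*:P\in\cP_t\cap I_M\}$.

\begin{lemma}\label{lem:bundle}
We have $\deg\cW_{t,M}\ge-\chi M(M-1)/2$.
\end{lemma}

\begin{proof}
Send a local section $c$ of $\cW_{t,j}$ to the coefficient of $\xi^j$ in $P^\sharp$, multiplied by $(d\tau)^j$. This rational $j$-differential does not depend on $\tau$. We claim that it is a section of $\Omega_X(S)^{\otimes j}$.

Take for $\tau$ a local parameter at a point $x_0$ where $c$ is regular. If $x_0\notin S$, then $P^\sharp\in k[[\tau,\xi]]$. If $x_0\in S$, put $\xi=\tau\eta$, so that $\tau(x')=\tau(1+\eta)$. Then $\varphi(x')^m/\varphi(x)^m\in k[[\tau,\eta]]$, and so the coefficient of $\xi^j$ has a pole of order at most $j$. This proves the claim.

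We obtain a map $\cW_{t,j}\to\Omega_X(S)^{\otimes j}$ with kernel $\cW_{t,j+1}$. Hence $\deg\cW_{t,j+1}\ge\deg\cW_{t,j}-j\chi$, and $\cW_{t,0}$ is trivial.
\end{proof}

\begin{lemma}\label{lem:count}
Let $M\ge1$ be an integer and $B\ge1$ a real number. Suppose that one of the following holds:
\begin{itemize}
\item[(a)] some $P\in\cP_B\cap I_M$ satisfies $P(1,1)\ne0$;
\item[(b)] $\cP_{B-1}$ maps onto $K[U,V]/I_M$.
\end{itemize}
Then $N\le\chi M/2+2Bd/M$.
\end{lemma}

\begin{proof}
As $u\ne1$, the polynomial $U-1$ is invertible modulo $I_M$. If (b) holds, we can choose an inverse $P'\in\cP_{B-1}$, and then $P=1-(U-1)P'$ satisfies (a). So assume (a), and replace $B$ by its integer part.

Let $E$ be the supremum of the divisors of zeros of $u$ and $v$, so that $\deg E\le2d$. The linear form $c\mapsto\sum c_m\varphi^{-m}$ sends $P^*$ to $P(1,1)$. It therefore defines a non-zero map $\cW_{B,M}\to\cO_X(BE)$.

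Let $x_0\notin S$ satisfy $\varphi(x_0)=(1,1)$, and let $c$ be a section of $\cW_{B,M}$ near $x_0$. The corresponding function $P^\sharp$ is regular at $(x_0,x_0)$ and vanishes to order at least $M$ along the diagonal. Hence $P^\sharp(x,x_0)=\sum c_m(x)\varphi(x)^{-m}$ vanishes to order at least $M$ at $x_0$.

So the image of our map has degree at most $2Bd-MN$. Its kernel is a subsheaf of a trivial bundle and has degree at most $0$. Thus $\deg\cW_{B,M}\le2Bd-MN$, and we apply Lemma~\ref{lem:bundle}.
\end{proof}

\subsection{Curves of exceptional contact}

We first show that the estimate of Lemma~\ref{lem:count} can fail only because of a single curve.

\begin{lemma}\label{lem:dich}
Let $M\ge1$ be an integer, $t=\lceil\sqrt{2M}\,\rceil$ and $B\ge6t$. If $N>\chi M/2+2Bd/M$, then there is an irreducible $G\in K[U,V]$ of degree $s\le t$ such that
$$
\nu(G)\ge sB/2\qquad\text{and}\qquad G(1,1)=0.
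$$
\end{lemma}

\begin{proof}
Suppose first that no irreducible $G\in\cP_t$ has $\nu(G)\ge(B/2)\deg G$. By factorisation,
\begin{equation}\label{eq:small}
\nu(P)\le(B/2)\deg P\qquad\text{for all non-zero }P\in\cP_t.
\end{equation}
Since $\dim\cP_t>M$, there is a non-zero $P\in\cP_t$ with $\nu(P)\ge M$. Write $\nu(P)=AQ+r$ with $1\le A<p$ and $0\le r<Q$. By Lucas' theorem, $p\nmid\binom{\nu(P)}{jQ}$ for $0\le j\le A$. So by Lemma~\ref{lem:contact}(i) the polynomials $P_j=D_{\nu(P)-jQ}P\in\cP_t$ satisfy
$$
\nu(P_j)=jQ,\qquad 0\le j\le A.
$$

In particular $I_Q\cap\cP_t\ne0$. By Lemma~\ref{lem:contact}(ii), the prime ideal $\fp_Q$ also has a non-zero element of degree at most $t$. Hence it has an element $G_1$ of degree $s_1\le t$ which is irreducible over $K^Q$. By~\eqref{eq:small} we have $Q/s_1\le B/2$.

For polynomials of degree at most $s_1+\lceil Q/s_1\rceil$, the dimension~\eqref{eq:dim} exceeds $Q$. So $\fp_Q$ has an element of at most this degree which is not a multiple of $G_1$. It is coprime to $G_1$ over $K^Q$, and hence over $K$. By Lemma~\ref{lem:contact}(iii), the polynomials of degree at most
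$$
2s_1+Q/s_1-1\le2t+B/2-1
$$
map onto $K[U,V]/I_Q$. Thus $\nu$ takes each of the values $0,\ldots,Q-1$ on these polynomials.

Multiplying by the $P_j$, we find that $\nu$ takes every value below $(A+1)Q$ on polynomials of degree at most $3t+B/2-1\le B-1$. Since $(A+1)Q>M$, condition (b) of Lemma~\ref{lem:count} holds. This contradicts the assumption on $N$.

So there is an irreducible $G$ of degree $s\le t$ with $\nu(G)\ge sB/2$. Its power $G^j$ with $j=\lceil2M/(sB)\rceil$ lies in $I_M$ and has degree at most $s+2M/B\le B$. By Lemma~\ref{lem:count}(a) we must have $G(1,1)=0$.
\end{proof}

For a non-zero polynomial with coefficients $c_m\in K$, let
$$
\hgt(c)=-\sum_{x\in X}\min_m\ord_xc_m
$$
be its height. It bounds the degree of every quotient of two non-zero coefficients.

\begin{lemma}\label{lem:props}
Let $G\in K[U,V]$ be irreducible of degree $s$, with one coefficient equal to $1$, and suppose that $\nu(G)>2s^2$. Then:
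\begin{itemize}
\item[(i)] $N\le\chi s^2/2+6d/s$;
\item[(ii)] $\hgt(G^*)\le4\chi s^2$;
\item[(iii)] if $d>\chi s$, there is a largest $Q$ with $G\in K^Q[U,V]$, and it satisfies $Q\ge\nu(G)-s^2$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) For $t=2s$ the dimension~\eqref{eq:dim} exceeds $s^2$. So $\cP_{2s}\cap I_{s^2}$ contains a polynomial coprime to $G$. By Lemma~\ref{lem:contact}(iii), condition (b) of Lemma~\ref{lem:count} holds with $M=s^2$ and $B=3s$.

(ii) Put $M=2s^2+1$. By Lemma~\ref{lem:contact}(iii), we have $\cP_{2s}\cap I_M=G\cP_s$. The vector $G^*$ spans a line subbundle of degree $-\hgt(G^*)$. Multiplication by it is injective on every fibre, since $k[U,V]$ is a domain. Hence
$$
\deg\cW_{2s,M}=-\hgt(G^*)\,(s+1)(s+2)/2,
$$
and Lemma~\ref{lem:bundle} gives
$$
\hgt(G^*)\le\frac{2\chi s^2(2s^2+1)}{(s+1)(s+2)}\le4\chi s^2.
$$

(iii) We have $G(u,v)=0$. If $G\in k[U,V]$, then Lemma~\ref{lem:RH} gives $d\le\chi s$, which is excluded. So a largest $Q$ exists, and $D_QG\ne0$. The polynomial $D_QG$ has degree at most $s$, and it has coefficient $0$ where $G$ has coefficient $1$. So it is coprime to $G$. By Lemma~\ref{lem:contact}(i) and (iii), we get $\nu(G)-Q\le s^2$.
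\end{proof}

We now combine these facts.

\begin{prop}\label{prop:main}
Suppose that $N^3\ge20000\chi^2d^2$. Then there are a power $Q$ of $p$ and an irreducible polynomial
$$
G=\sum_{m\in\Sigma}f_m^Q\,\bU^m\in K[U,V]
$$
of degree $s$, with all $f_m\in K^*$ and $f_{m_0}=1$ for some $m_0\in\Sigma$, such that the following hold with $c_m=f_m^Q\varphi^m$:
\begin{itemize}
\item[(i)] $G(u,v)=G(1,1)=0$, and $\Sigma$ is not contained in a line;
\item[(ii)] $s\le12d/N$, \ $Q\ge sN^2/(96\chi d)$ \ and \ $Q>4\chi s^2$;
\item[(iii)] $\deg(c_m/c_{m'})\le4\chi s^2$ for all $m,m'\in\Sigma$, and the $f_m$ are $S$-units, not all $p$-th powers;
\item[(iv)] $N\le2\chi Q$.
\end{itemize}
\end{prop}

\begin{proof}
As $d\ge N$, we have $N\ge20000\chi^2$. Put
$$
M=\Bigl\lfloor\frac N{4\chi}\Bigr\rfloor\ge\frac N{8\chi},\qquad B=\frac{NM}{4d}\ge\frac{N^2}{32\chi d}.
$$
Then $\chi M/2+2Bd/M<N$. Also $N^2M\ge2500d^2$, so $B\ge12\sqrt M\ge6t$, where $t=\lceil\sqrt{2M}\,\rceil$. Lemma~\ref{lem:dich} gives an irreducible $G$ of degree $s\le t\le B/6$ with $G(1,1)=0$ and $\nu(G)\ge sB/2\ge3s^2$. We scale $G$ so that one coefficient is $1$, and apply Lemma~\ref{lem:props}.

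Since $\chi s^2/2\le2\chi M\le N/2$, part (i) of that lemma gives $s\le12d/N$. In particular $\chi s<d$. So part (iii) provides $Q$, with
$$
Q\ge sB/2-s^2\ge sB/3\ge\frac{sN^2}{96\chi d}.
$$
This exceeds $4\chi s^2$, because $s\le12d/N$ and $N^3>4608\chi^2d^2$. We have proved (ii).

Suppose that $\Sigma$ lies in a line. Then $G$ is a monomial times a polynomial in $\bU^e$, for a primitive $e\in\Z^2$. As $G$ is irreducible and $G(1,1)=0$, it equals $\bU^e-1$ up to a monomial and a scalar. Then $G(u,v)=0$ gives $\varphi^e=1$, contrary to independence. This proves (i).

The degree bound in (iii) is Lemma~\ref{lem:props}(ii). For $x\notin S$, the integer $\ord_x(c_m/c_{m_0})=Q\ord_xf_m$ is less than $Q$ in absolute value, so it is zero. Hence the $f_m$ are $S$-units. They are not all $p$-th powers, by the choice of $Q$.

For (iv), consider the rational $Q$-differential
$$
\Psi=\sum_mc_m\Bigl(\frac{df_m}{f_m}\Bigr)^Q=\sum_m\varphi^m(df_m)^Q=(D_QG)(u,v)\,(d\tau)^Q.
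$$
It is not zero. Indeed, otherwise $D_QG\in\fp_Q$, and Lemma~\ref{lem:contact}(iii) for $G$ and $D_QG$ gives $Q\le s^2$. From $G(1,1)=0$ we get $\sum f_m=0$, and so $\sum df_m=0$. Therefore $\Psi$ vanishes at each of the $N$ points outside $S$ where $\varphi=(1,1)$. On the other hand, $\Psi$ is a section of $\Omega_X(S)^{\otimes Q}$ twisted by the divisor $-\min_m\dv c_m$, which is supported in $S$ and has degree $\hgt(G^*)$. Hence $N\le\chi Q+4\chi s^2\le2\chi Q$.
\end{proof}

\subsection{Families of translates}

We keep the notation of Proposition~\ref{prop:main}. Let $\Lambda\subseteq\Z^2$ be the lattice generated by the vectors $m-m_0$, $m\in\Sigma$. Every triangle with vertices in $\Sigma$ has area at most $s^2/2$, and $\Sigma$ is not contained in a line. Hence $[\Z^2:\Lambda]\le s^2$.

\begin{lemma}\label{lem:linear}
Suppose that there is a homomorphism $\delta:\Lambda\to\Div(X)$ with
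\begin{equation}\label{eq:linear}
\delta(m-m_0)=\dv(c_m/c_{m_0}),\qquad m\in\Sigma.
\end{equation}
Let $e_1,e_2$ be any basis of $\Lambda$. Put $\psi(\bw)=(\bw^{e_1},\bw^{e_2})$, and let $l(m)\in\Z^2$ be the coordinate vector of $m-m_0$ in this basis. Then there are non-constant pairs of $S$-units $y,z$ and an irreducible Laurent polynomial $G_0=\sum_{m\in\Sigma}\lambda_m\bU^{l(m)}$ with $\lambda_m\in k^*$, such that
$$
\psi\circ\varphi=y/z,\qquad\dv y_i=\delta(e_i),\qquad z_i\in K^Q,\qquad G_0(y)=G_0(z)=0.
$$
\end{lemma}

\begin{proof}
Write $e_i=\sum_mr_{i,m}(m-m_0)$ with integers $r_{i,m}$, and put
$$
z_i=\prod_mf_m^{Qr_{i,m}},\qquad y_i=\varphi^{e_i}z_i=\prod_m(c_m/c_{m_0})^{r_{i,m}}.
$$
Then $\dv y_i=\delta(e_i)$. By~\eqref{eq:linear}, we have $c_m/c_{m_0}=\lambda_my^{l(m)}$ with $\lambda_m\in k^*$. Dividing by $\varphi^{m-m_0}$ gives $f_m^Q=\lambda_mz^{l(m)}$. Thus
$$
G=\bU^{m_0}\,G_0\bigl(z\cdot\psi(\bU)\bigr).
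$$
So $G_0$ is irreducible because $G$ is. The relations $G(u,v)=0$ and $G(1,1)=0$ become $G_0(y)=0$ and $G_0(z)=0$.

The pair $z$ is not constant, since some $f_m$ is not. If $y$ were constant, then $u^r$ and $v^r$ would be $Q$-th powers for $r=[\Z^2:\Lambda]\le s^2<Q$. Then $u$ and $v$ would both be $p$-th powers, which is excluded.
\end{proof}

\section{Proofs of Main Results}

\subsection{Proof of Theorem~\ref{thm:units}}\label{sec:pfA}

We have $N^5\ge19^5\chi^2d^4$ and $d\ge N$, so Proposition~\ref{prop:main} applies. By its part (ii),
$$
\frac Q{12\chi s^4}\ge\frac{N^2}{1152\,\chi^2ds^3}\ge\frac{N^5}{1152\cdot12^3\,\chi^2d^4}>1.
$$

Choose $m',m''\in\Sigma$ such that $m_0,m',m''$ are not collinear. For each $m\in\Sigma$, Cramer's rule gives a relation
$$
r(m-m_0)=r'(m'-m_0)+r''(m''-m_0)
$$
with integers $r\ne0$, $r'$, $r''$ of absolute value at most $s^2$. In the function
$$
(c_m/c_{m_0})^r(c_{m'}/c_{m_0})^{-r'}(c_{m''}/c_{m_0})^{-r''}
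$$
the powers of $\varphi$ cancel, so it is a $Q$-th power. Its degree is at most $12\chi s^4<Q$, so it is constant. Therefore $m-m_0\mapsto\dv(c_m/c_{m_0})$ is the restriction of a linear map $\Q^2\to\Div(X)\otimes\Q$. This gives~\eqref{eq:linear}.

Let $\mathcal K$ be the convex hull of $\Sigma-\Sigma$. A plane lattice has a basis attaining its two successive minima for any given norm, and $\mathcal K$ contains two independent vectors of $\Lambda$. So $\Lambda$ has a basis $e_1,e_2\in\mathcal K$. We apply Lemma~\ref{lem:linear} with this basis, and take for $\cY$ the curve $G_0=0$.

It remains to check the sizes. First, $\deg\psi\le s^2$. Next, the function $e\mapsto\frac12\sum_x|\delta(e)_x|$ extends to a seminorm on $\mathbb R^2$. It is at most $4\chi s^2$ on $\Sigma-\Sigma$, and hence on $\mathcal K$. So $\deg y_i\le4\chi s^2$. Finally, some $z_i$ is a non-constant $Q$-th power, and so
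$$
Q\le\deg z_i\le\deg y_i+\deg\varphi^{e_i}\le Q/3+2sd.
$$
Thus $Q\le3sd$. The stated bounds now follow from $s\le12d/N$ and Proposition~\ref{prop:main}(iv).
\qed

\subsection{Proof of Theorem~\ref{thm:curves}}\label{sec:pfB}

Let $X,S,\iota$ be attached to $\cC$ as in Section~2.1. Implied constants depend only on $D$.

We first reduce to the case in which
\begin{equation}\label{eq:sat}
\iota^m\in K^p\quad\text{only for}\quad m\in p\Z^2.
\end{equation}
Consider the group of $m\in\Z[1/p]^2$ for which $\iota^m$, an element of the perfect closure of $K$, lies in $K$. It embeds in $\Z^S$ by $m\mapsto\dv\iota^m$, so it is a lattice containing $\Z^2$. A basis attaining the successive minima of the norm $\deg\iota^m$ gives a pair $\iota'$ of $S$-units of degree at most $D$ which satisfies~\eqref{eq:sat}. We have $\iota=\psi_0\circ\iota'$, where $\psi_0$ is an isogeny whose degree is a power of $p$. Now $\psi_0$ is an automorphism of the abstract group $\G$, and it maps the curve $\iota'(X\setminus S)$, of degree at most $2D$, onto $\cC$. So it identifies the $n$-torsion points and the Frobenius symmetries of the two curves. We may thus assume~\eqref{eq:sat}.

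Put $\varphi=[n]\iota$. This pair is independent and separable, with $d\le Dn$ and $N\ge\#(\cC\cap\mu_n^2)$. Suppose that $N\ge\gamma n^{3/4}$, where $\gamma$ is sufficiently large in terms of $D$. Then Proposition~\ref{prop:main} applies and gives
\begin{equation}\label{eq:sizes}
s\le\frac{12Dn^{1/4}}\gamma,\qquad\frac Q{s^3}\ge\frac{N^4}{96\cdot12^2\,\chi d^3}>16D\chi.
\end{equation}

For $x\in X$ and $m\in\Sigma$, consider the pair of integers
$$
i=\ord_x\iota^{m-m_0},\qquad j=\ord_x(c_m/c_{m_0}).
$$
They satisfy $j\equiv ni\pmod Q$, $|i|\le2Ds$ and $|j|\le4\chi s^2$. For any two such pairs, $ij'-i'j$ is divisible by $Q$ and has absolute value at most $16D\chi s^3<Q$. So it is zero. Some pair has $i\ne0$. Hence there is one fraction $\beta/\alpha$ in lowest terms, with $1\le\alpha\le2Ds$, such that $j=i\beta/\alpha$ for all pairs. In other words,~\eqref{eq:linear} holds with
$$
\delta(e)=\frac\beta\alpha\dv\iota^e.
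$$
We apply Lemma~\ref{lem:linear}, taking for $e_1$ a shortest non-zero vector of $\Lambda$ in the Euclidean norm. As $y$ is not constant, $\beta\ne0$, and $y$ is independent.

Next we show that
\begin{equation}\label{eq:beta}
|\beta|\le2\chi s.
\end{equation}
The pair $y$ is separable. Otherwise $\varphi^{e_1},\varphi^{e_2}\in K^p$, so $\Lambda\subseteq p\Z^2$ by~\eqref{eq:sat}. Then $G$ would be a monomial times a $p$-th power, which contradicts its irreducibility. Further, $|e_1|\le(4/3)^{1/4}[\Z^2:\Lambda]^{1/2}$. So for $m,m'\in\Sigma$ the second coordinates of $l(m)$ and $l(m')$ differ by
$$
\frac{|\det(e_1,m-m')|}{[\Z^2:\Lambda]}\le2s.
$$
Since $G_0(y)=0$, it follows that $[k(y):k(y_1)]\le2s$. By Lemma~\ref{lem:RH}, we get $\deg y_1\le2\chi s$. But $\alpha\dv y_1=\beta\dv\iota^{e_1}$, so $\dv y_1$ is a non-zero divisor divisible by $\beta$. This proves~\eqref{eq:beta}.

Comparing divisors, we see that up to constant factors in $\G$,
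$$
[\alpha]y=[\beta]\psi(\iota),\qquad[\alpha]z=[\beta-n\alpha]\psi(\iota).
$$
Both $y$ and $z$ have dense image in the curve $G_0=0$. Hence $[\beta-n\alpha]\psi(\cC)$ is a translate of $[\beta]\psi(\cC)$. By~\eqref{eq:sizes} and~\eqref{eq:beta} we have $|\beta|<n/2$, so $|\beta-n\alpha|>|\beta|$. By Lemma~\ref{lem:transl}(ii), the curve $\cC$ has a Frobenius symmetry $F(\bw)=\bg\cdot[\varepsilon Q_1]\bw$ with
$$
n\alpha=\beta(1-\varepsilon Q_1).
$$
In particular $Q_1\le n\alpha+1\ll n^{5/4}$.

Now let $\bw\in\cC\cap\mu_n^2$, and put $\bz=[\varepsilon Q_1-1]\bw$. Then $[\beta]\bz=(1,1)$, and $\bg\bz\bw=F(\bw)\in\cC$. If $\bg\bz$ lies in the stabiliser $H$ of $\cC$, then $(\bg\bz)^{-1}F$ is a Frobenius symmetry of exponent $\varepsilon Q_1$ which fixes $\bw$. Otherwise $\bw$ is one of at most $D^2$ points of $\cC\cap(\bg\bz)^{-1}\cC$. There are at most $\beta^2$ values of $\bz$. So the second case accounts for at most $\beta^2D^2\ll n^{1/2}$ points. This proves the first assertion, with $Q_1$ as the required power of $p$.

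By Lemma~\ref{lem:transl}(i), there are at most $D^2$ symmetries of exponent $\varepsilon Q_1$. Lemma~\ref{lem:Weil} therefore gives, in the present case,
\begin{equation}\label{eq:refined}
\#(\cC\cap\mu_n^2)\ll\frac{\gcd(n,Q_1-\varepsilon)^2}{Q_1}+n^{5/8}.
\end{equation}
This implies~\eqref{eq:curves}.
\qed

\subsection{Proofs of Theorem~\ref{thm:upper} and Corollary~\ref{cor:shift}}\label{sec:pfC}

Let $\cC$ be the curve parametrised by $(a,b)$. It is not a coset, and its degree is at most $\max(\deg a,\deg b)$. Its two coordinate functions have a single, common pole on the smooth model. The same is then true for every translate of $[Q]\cC$. If $\cC$ had a symmetry of negative exponent, its coordinate functions would also have a single, common zero, and they would not be independent. So $\varepsilon=1$ in~\eqref{eq:refined}, and
$$
\#(\cC\cap\mu_n^2)\ll n^{3/4}+\Delta_p(n).
$$
As $p\nmid n$, a root $t$ of $a^n-1$ has the same multiplicity in $a^n-1$ as in $a-a(t)$. Hence
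$$
\deg\gcd(a^n-1,b^n-1)\le\deg a\cdot\#(\cC\cap\mu_n^2).
$$

For general $h_1,h_2$ we argue as in~\cite[Section~3.1]{Os}. The greatest common divisor divides the product of the polynomials $\gcd(a^n-\omega_1,b^n-\omega_2)$, where $\omega_i$ runs over the roots of $h_i$ with multiplicity. Dividing $a$ and $b$ by $n$-th roots of $\omega_1$ and $\omega_2$ does not change their degrees, so the above bound applies to each factor.

Suppose that $h^2/Q>n^{3/4}$, where $h=\gcd(n,Q-1)$. Write $n=\beta h$ and $Q-1=\alpha h$. Then
\begin{equation}\label{eq:ratio}
\frac{h^2}Q=\frac n{\alpha\beta}\Bigl(1-\frac1Q\Bigr),
\end{equation}
so $\alpha\beta<n^{1/4}$, and also $Q<n^{5/4}$. For $n\le Y$ there are $O(Y^{1/4}(\log Y)^2)$ such triples $(\alpha,\beta,Q)$, and each determines $n$. This proves Theorem~\ref{thm:upper}.

For the corollary, take $a=T$ and $b=(1-\lambda_1T)/\lambda_2$. We have $\gcd(n,Q-1)=\#(\cG\cap\F_Q)$. Replacing $\F_Q$ by $\F_Q\cap\F_q$ does not change this number and does not increase $Q$.
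\qed

\subsection{Proofs of Theorem~\ref{thm:asymp} and Corollary~\ref{cor:limit}}\label{sec:pfD}

By (R2) the pair $a,b$ is independent. Let $\cC$ be the curve it parametrises. By (R1), the parametrisation is injective and unramified outside $O(1)$ points, and at these points the multiplicities are $O(1)$. So
$$
\deg\gcd(a^n-1,b^n-1)=\#(\cC\cap\mu_n^2)+O(1).
$$
By (R1), (R2) and Kummer theory, $[r]^{-1}\cC$ is irreducible for all $r$ prime to $p$.

Let $\bg\cdot[Q]$ be a Frobenius symmetry; we saw above that negative exponents do not occur. Let $\sigma$ be the $Q$-th power map on $\F_q$. Then $(g_1a^\sigma,g_2b^\sigma)$ is a second birational polynomial parametrisation of $\cC$. So it differs from $(a,b)$ by a substitution of degree one. By (R3), $\bg=(1,1)$ and $Q$ is a power of $q$. Thus the Frobenius symmetries of $\cC$ are exactly the maps $[q^j]$, $j\ge1$.

Theorem~\ref{thm:curves} and the second part of Lemma~\ref{lem:Weil} now give
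$$
\#(\cC\cap\mu_n^2)\le\Delta_q(n)+O(n^{3/4}).
$$
The reverse inequality is trivial if $\Delta_q(n)\le n^{3/4}$. Otherwise the maximum defining $\Delta_q(n)$ is attained at some $Q<n^{5/4}$, and Lemma~\ref{lem:Weil} gives at least $\Delta_q(n)-O(n^{5/8})$ points. This proves Theorem~\ref{thm:asymp}.

For the corollary it suffices to find the limit points of $\Delta_q(n)/n$. Let $Q$ attain the maximum, so that $\Delta_q(n)\le Q$. If $n\to\infty$ and $\Delta_q(n)/n$ stays bounded away from $0$, then $Q\to\infty$. By~\eqref{eq:ratio}, every non-zero limit point has the form $1/(\alpha\beta)$ with $p\nmid\alpha\beta$.

Conversely, fix $j$ prime to $p$, and let $n=j(Q-1)$ with $Q=q^i\to\infty$. Then $\Delta_q(n)\ge(Q-1)^2/Q$. Suppose that the maximum is attained at $Q'\ne Q$. Since $\Delta_q(n)\le Q'\le n^2/\Delta_q(n)$, both $Q/Q'$ and $Q'/Q$ are bounded in terms of $j$. Then $\gcd(Q-1,Q'-1)$ is bounded, and so is $\Delta_q(n)$. This is impossible for large $Q$. Hence $\Delta_q(n)/n\to1/j$. Finally, $0$ is a limit point because the set of limit points is closed.
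\qed

\section{Final Comments and Questions}\label{sec:final}

\subsection{The exponent}

In view of~\eqref{eq:CZ}, the natural error term in Theorem~\ref{thm:asymp} is $O(n^{2/3})$. We have not been able to prove this. Proposition~\ref{prop:main} already applies when $N$ exceeds a large multiple of $n^{2/3}$. The exponent $3/4$ is needed to ensure that $Q$ is large compared with $s^3$, which we use to establish~\eqref{eq:linear}. In Theorem~\ref{thm:units} the corresponding requirement is that $Q$ be large compared with $\chi s^4$.

\begin{problem}
Can $n^{3/4}$ be replaced by $n^{2/3}$ in Theorems~\ref{thm:curves} and~\ref{thm:asymp}? Can it be replaced in~\eqref{eq:curves} by $n^{\eta}$ for every $\eta>0$?
\end{problem}

A positive answer to the second question would come close to an Ailon--Rudnick theorem in characteristic $p$, once the contribution of subfields is removed.

\subsection{Further extensions}

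Over $\C$, Ostafe~\cite[Section~4.1]{Os} asks about greatest common divisors of general multivariate polynomials evaluated at powers. In characteristic $p$ several powers of the Frobenius map may then interact, and it would be interesting to find the analogue of $\Delta_q(n)$. One may also ask for a version of Theorem~\ref{thm:curves} for curves in abelian surfaces over $\overline{\F}_p$.

\end{document}
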